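# A power saving in the Mizohata–Takeuchi estimate for the hyperbolic and elliptic paraboloids in $\mathbb R^3$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kim and Wang proved the local Mizohata–Takeuchi estimate for the hyperbolic paraboloid in $\mathbb R^3$ with a loss of $R^{1/2+\varepsilon}$. We prove it with a loss of $R^{1/2-c}$, where $c>0$ is an absolute constant. The same proof improves the bound of Carbery, Iliopoulou and Wang for the elliptic paraboloid in $\mathbb R^3$.

## 1. Introduction

Let $J$ be $\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$ or the identity, and let $\phi(\xi)=\frac12\xi\cdot J\xi$. Thus $\phi(\xi)$ is $\xi_1\xi_2$ or $|\xi|^2/2$. Put $\tilde\xi=(\xi,\phi(\xi))$, $e(z)=e^{2\pi iz}$, and
$$Eg(p)=\int g(\xi)\,e(p\cdot\tilde\xi)\,d\xi .$$
We write points of $\mathbb R^3$ as $p=(x,t)$ or $q=(y,s)$, and call the last coordinate *time*. For a weight $w\ge0$, let $\|Xw\|_\infty$ be the supremum of its integrals over lines. The local Mizohata–Takeuchi problem asks for which $\alpha$ one has
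$$\int_{B_R}|Eg|^2w\le CR^{\alpha}\|Xw\|_\infty\|g\|_2^2\qquad\text{for all }R\ge1,\ w\ge0,\ g\in L^2([-1,1]^2).\tag{1.1}$$

**Previous results.** The best known range is $\alpha>1/2$. It is due to Carbery, Iliopoulou and Wang [CIW] in the elliptic case. In the hyperbolic case it is due to Kim and Wang [KW, Theorem 1.1], who ask whether the power $1/2$ can be improved for this surface.

There are two known obstacles. Guth showed that the decoupling axioms alone cannot give a better exponent (see [CIW, §7]). Cairo and Zhang [CZ] showed that $\alpha\ge1/2$ is necessary for certain arbitrarily small $C^2$ perturbations of either surface.

For the paraboloids themselves, Cairo [C] showed that $\alpha=0$ fails. Cairo, Gottlieb Fenves, Kovač, Oliveira, Zakharov and Zhang [C+] showed that some small $\alpha>0$ fails.

**Theorem 1.** *There is an absolute constant $c>0$ such that (1.1) holds with $\alpha=\frac12-c$, both for $\phi(\xi)=\xi_1\xi_2$ and for $\phi(\xi)=|\xi|^2/2$.*

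Together with [C+], this places the optimal exponent strictly between $0$ and $1/2$. We argue by contradiction and do not compute $c$. As in [KW, Theorem 1.1], $\|Xw\|_\infty$ involves lines in all directions, and our proof does use horizontal lines.

**Outline.** If the theorem fails, there are finite sets $W$ with few points near any line for which the exponent $1/2$ is attained. In §3 we show that, at a suitable scale, $W$ is either $3/2$-dimensional or well spaced. In both cases a bilinear exponential sum over $W$, with phase $\phi(x-y)/(t-s)$, has essentially no cancellation.

Counting additive quadruples excludes the first case (§4). In the second case we show that $W$ lies locally in horizontal planes (§§5–6). These horizontal slices are approximate groups preserved by many dilations, which forces a rich line (§7).

The ideas we borrow are Vinogradov's method in the form of the double large sieve [BI], the large additive energy of large spectra [S], the broad–narrow dichotomy [BG], and the ring structure of dilations that nearly preserve a set [BKT].

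## 2. Preliminaries

### 2.1. Conventions

All objects depend on a sequence $R\to\infty$, and we pass to subsequences freely. We write $A\lessapprox B$ for $A\le R^{o(1)}B$, and $A\approx B$ if also $B\lessapprox A$. In statements about a family of objects, the $o(1)$ is uniform over the family.

*Few* means $\lessapprox1$. A *dense* subset is one of relative size $\gtrapprox1$. If a conclusion holds with losses $R^{O(\varepsilon)}$ for every fixed $\varepsilon>0$, a diagonal argument gives it with losses $R^{o(1)}$. We call this *letting $\varepsilon\to0$*.

Scales are rounded to powers of two, and errors $O(R^{-100})$ are ignored. The symbol $\mathbb E$ denotes an average.

### 2.2. Quoted results

**The known weighted estimate.** For $g$ supported in $[-1,1]^2$,
$$\int_{B_T}|Eg|^2w\le C_\varepsilon T^{1/2+\varepsilon}\sup_\ell\Big(\int_{N_1(\ell)}w^2\Big)^{1/2}\|g\|_2^2 .$$
Here $N_1(\ell)$ is the 1-neighbourhood of $\ell$, and $\ell$ ranges over lines parallel to $(-J\xi,1)$ with $\xi\in\operatorname{supp}g$. In the hyperbolic case this is [KW, Theorem 1.2]. In the elliptic case it follows from [CIW, Theorem 1.2] by covering a $T^{1/2}$-tube with $O(T)$ unit tubes. By the usual spatial localization, $B_T$ may be replaced by $\mathbb R^2\times[-T,T]$.

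For a square $\tau$ with centre $\xi_\tau$ and side $\eta$, the *$\tau$-coordinates* of $(x,t)$ are
$$(\eta(x+tJ\xi_\tau),\ \eta^2t).$$
Let $\mu$ be a measure whose times lie in an interval of length $T\ge\eta^{-2}$. Suppose it gives mass at most $a$ to each unit cube in $\tau$-coordinates, and at most $b$ to each tube $\{|x+tJ\xi-x_0|\le\eta^{-1}\}$ with $\xi\in\tau$. Rescaling, and smoothing $\mu$ at unit scale, gives
$$\int|Eg|^2d\mu\le C_\varepsilon T^\varepsilon\eta^3(Tab)^{1/2}\|g\|_2^2\qquad(\operatorname{supp}g\subset\tau).\tag{2.1}$$

**The double large sieve** [BI, Lemma 2.4]. Let $(a,X)$ and $(b,Y)$ be independent random pairs, with $|a|,|b|\le1$ and $X,Y\in\mathbb R^D$ of size $\lessapprox1$. Here $D$ is fixed. Let $\Lambda_i\ge1$. Let $\omega_X$ be the largest probability that $a\ne0$ and $X$ lies in a given box with sides $\Lambda_i^{-1}$, and define $\omega_Y$ likewise. Then
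$$\Big|\mathbb E\,ab\,e\Big(\sum_i\Lambda_iX_iY_i\Big)\Big|^2\lessapprox\omega_X\omega_Y\prod_i\Lambda_i.\tag{2.2}$$

**Additive combinatorics** [TV, Chapters 2 and 6]. Write $A\prec B$ if few translates of $B$ cover $A$. For subsets of $\mathbb Z^2$ of size $R^{O(1)}$ we use three facts.

- If $P$ has $\gtrapprox|P|^3$ additive quadruples, it has a dense subset $P'$ with $|P'-P'|\lessapprox|P'|$ (Balog–Szemerédi–Gowers).
- If $|A-B|\lessapprox|B|$, then $A\prec B$ (choose the translates at random from $A-B$).
- If $|P-P|\lessapprox|P|$, then $iP-jP\prec P$ for the iterated sumsets with fixed $i,j$ (Plünnecke–Ruzsa and the previous fact).

### 2.3. Gram norms

Let $\chi(\xi)=e^{-\pi|\xi|^2/2}$ and
$$\mathcal K(x,t)=E(\chi^2)(x,t)=\det(I-itJ)^{-1/2}\,e^{-\pi|x|^2/(1+t^2)}\,e\Big(\frac{-t\phi(x)}{1+t^2}\Big).\tag{2.3}$$
Then $|\mathcal K(p)|\lesssim(1+|p|)^{-1}$, and $\mathcal K$ is negligible when $|x|>(1+|t|)\log R$.

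For a finite set $V$, let $\lambda(V)$ be the norm of the matrix $(\mathcal K(p-q))_{p,q\in V}$. It is the best constant in each of the dual inequalities
$$\sum_{p\in V}|E(\chi g)(p)|^2\le\lambda\|g\|_2^2,\qquad\int\chi^2\Big|\sum_{p\in V}F(p)e(p\cdot\tilde\xi)\Big|^2d\xi\le\lambda\|F\|_2^2 .$$
Define $\lambda(V,\Omega)$ in the same way, with $1_\Omega$ in place of $\chi$. These quantities are monotone and subadditive in $V$ and $\Omega$. Summing over unit squares $\tau$ with integer centres, we have
$$\lambda(V,[-1,1]^2)\lesssim\lambda(V)\le\sum_\tau(\sup_\tau\chi^2)\,\lambda(V,\tau).\tag{2.4}$$
If the times of $V$ lie in an interval of length $T\ge1$, then the decay of $\mathcal K$ gives $\lambda(V)\lessapprox\lambda(V\cap B)$ for some cube $B$ of side $T$.

### 2.4. Resonance

Put $\Phi(x,t)=-\phi(x)/t$. We say that $P$ *resonates with* $Q$ if there is a function $b$ on $Q$, with $|b|\le1$, such that
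$$\big|\mathbb E_{q\in Q}\,b(q)\,e(\Phi(p-q))\big|\gtrapprox1\qquad\text{for every }p\in P.\tag{2.5}$$
Passing to $\tau$-coordinates changes $\Phi$ by a linear function, so it preserves resonance. Discarding small pieces and averaging gives the following principle.

**(P)** *If $P$ resonates with $Q$, and $Q$ is split into $N$ pieces, then a dense subset of $P$ resonates with a piece of size $\gtrapprox|Q|/N$. The lower bound in (2.5) drops by a factor of at most $4$.*

**Lemma 2.** *Let $n$ be a positive power of $R$. Let $P,Q$ lie in a ball of radius $\lessapprox n$ and be separated in time by $\gtrapprox n$. Suppose that $|Q|\lessapprox m$, $\|F\|_2^2\lessapprox m$, and*
$$\Big|\sum_{q\in Q}\mathcal K(p-q)F(q)\Big|\gtrapprox m/n\qquad(p\in P).$$
*Then a dense subset of $P$ resonates with a subset of $Q$ of size $\approx m$.*

*Proof.* Terms with $|F(q)|>R^\varepsilon$ contribute $\lessapprox R^{-\varepsilon}m/n$, so we discard them. Cut $P$ and $Q$ into cubes of side $R^{-\varepsilon}n$. By (2.3), on each pair of cubes $n\mathcal K(p-q)$ equals a constant of size $\lessapprox1$ times $e(\Phi(p-q))$, with error $\lessapprox R^{-\varepsilon}$. Pigeonhole a pair of cubes and let $\varepsilon\to0$. ∎

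## 3. Reduction to two cases

Suppose that Theorem 1 fails. Then along some sequence $R\to\infty$ there are $g$ and $w$, with $w$ supported in $B_R$, such that $\|Xw\|_\infty=\|g\|_2=1$ and $\int|Eg|^2w\gtrapprox R^{1/2}$.

For $p\in\mathbb Z^3$ let $w_p=\int_{p+[0,1]^3}w\le1$. Taylor expansion of $Eg$ on unit cubes gives a unit vector $g'\in L^2([-1,1]^2)$ with $\sum w_p|Eg'(p)|^2\gtrapprox R^{1/2}$. Select each $p$ independently with probability $w_p$. By Chernoff's inequality, outside an event of probability $R^{-10}$, every unit tube contains $O(\log R)$ selected points. Hence there is $W\subset\mathbb Z^3\cap B_{2R}$ with $\lambda(W)\gtrapprox R^{1/2}$ such that
$$\text{every unit tube contains few points of }W.\tag{T}$$
We derive a contradiction from this.

Dyadic pigeonholing on the tree of cubes of sides $2^{jT}$, with $T\to\infty$ slowly, extracts a dense uniform subset from any subset of $W$. Repeating this partitions $W$ into few uniform sets. By subadditivity, we may therefore assume that every dyadic cube of side $R^y$ meeting $W$ contains $R^{h(y)+o(1)}$ points of $W$, for some function $h$ on $[0,1]$.

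Let $W_I$ be the part of $W$ with times in $I$. Along a subsequence, define $\ell(y)$ by
$$\max_{|I|=R^y}\lambda(W_I)=R^{\ell(y)+o(1)}.$$
Then $\ell$ is nonnegative, nondecreasing and 1-Lipschitz. By (2.1), (2.4) and Schur's test,
$$\ell(1)=\tfrac12,\qquad\ell(y)\le\tfrac y2,\qquad\ell(y)\le\max_{z\le y}\,(h(z)-z).\tag{3.1}$$

**Lemma 3.** *For $0\le y\le1/2$ we have $h(y)\le\ell(y)+\ell(2y)$.*

*Proof.* Let $r=R^y$. To estimate $\lambda(W)$, we may take $g$ supported in $\{|\xi|\le\log R\}$. Partition frequency space into squares $\theta$ of side $1/r$, and time into intervals $I=[t_I,t_I+r^2)$. Let $\psi_\theta$ be a smooth bump equal to $1$ on $\theta$ and supported in $2\theta$.

For each $I$, Fourier series on the squares $2\theta$ give
$$g=\sum_Tc_T\varphi_T,\qquad c_T=rE(g1_\theta)(p_T),\qquad\varphi_T=\tfrac r4\,\psi_\theta\,e(-p_T\cdot\tilde\xi).$$
Here $T$ runs over pairs $(\theta,p_T)$ with $p_T\in\frac r2\mathbb Z^2\times\{t_I\}$. Any subsum has squared norm $\lesssim\sum|c_T|^2$.

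During $I$, the function $E(\chi\varphi_T)$ is negligible outside the tube of radius $R^\varepsilon r$ through $p_T$ with direction $(-J\xi_\theta,1)$. Split $I$ into intervals of length $r$. Let $n_T$ be the number of them during which this tube meets $W$.

A subsum can be estimated on all of $I$ at once, or on each short interval separately. Split the packets into two classes according to which estimate is better. This gives
$$\sum_{W_I}|E(\chi g)|^2\lessapprox\sum_Tv_T|c_T|^2,\qquad v_T=\min\big(R^{\ell(2y)},R^{\ell(y)}n_T\big).$$
Sum over $I$, and for each $\theta$ apply (2.1) to $\mu=\sum v_T\delta_{p_T}$. We may take $a\lesssim R^{\ell(2y)}$. By (T), a tube of radius $O(R^\varepsilon r)$ meets $\lessapprox R^{2\varepsilon}r^2R^{-h(y)}$ occupied $r$-cubes. So we may take $b\lessapprox r^2R^{\ell(y)-h(y)+2\varepsilon}$. Therefore
$$R^{1/2}\lessapprox\lambda(W)\lessapprox r^2\cdot r^{-3}(Rab)^{1/2}\lessapprox R^{\frac12(1+\ell(2y)+\ell(y)-h(y))+\varepsilon}.\qquad∎$$

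**Proposition 4.** *One of the following holds, where $B_r$ denotes any ball of radius $r$.*

**(A)** *For some positive power $M$ of $R$, we have $|W\cap B_r|\lessapprox r^{3/2}$ for $1\le r\le M^2$. Every occupied dyadic $M$-cube contains $\approx M^{3/2}$ points, and $\lambda(W\cap B)\gtrapprox M$ for some cube $B$ of side $M^2$.*

**(B)** *For some positive power $\rho$ of $R$, we have $|W\cap B_r|\lessapprox1+r^2/\rho$ for $1\le r\le\rho$, and $\lambda(W_I)\gtrapprox\rho$ for some interval $I$ of length $\rho^2$.*

*Proof.* Let $y\le1/2$. By (3.1) and Lemma 3, some $z\le y$ satisfies
$$\ell(y)\le h(z)-z\le\ell(z)+\ell(2z)-z\le\ell(z)\le\ell(y).$$
Hence
$$\ell(z)=\ell(y),\qquad h(z)=z+\ell(z),\qquad\ell(2z)=z.\tag{3.2}$$
Let $y_1$ be the largest zero of $\ell$. Since $\ell$ is 1-Lipschitz and $\ell(1)=1/2$, we have $y_1\le1/2$.

Suppose $y_1=0$. Taking $y=1/8$ in (3.2) gives $a=2z\in(0,1/4]$ with $\ell(a)=a/2$. Whenever $y\le 1/2$ and $\ell(y)=y/2$, we must have $z=y$ in (3.2), so $h(y)=3y/2$ and $\ell(2y)=y$. Also $h(y)\le3y/2$ on $[0,1/2]$ by Lemma 3. This gives (A) with $M=R^a$.

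Suppose $y_1>0$. Then $\ell(2y_1)=y_1$. This is given if $y_1=1/2$, and otherwise it follows from (3.2) as $y\downarrow y_1$. For $y\le y_1$, Lemma 3 gives $h(y)\le\ell(2y)\le\max(0,2y-y_1)$. This gives (B) with $\rho=R^{y_1}$. ∎

## 4. Case (A) is impossible

Split $B$ into time slabs of thickness $M^{2-\varepsilon}$. By Schur's test, pairs of points in equal or adjacent slabs contribute $\lessapprox M^{1-\varepsilon/2}$ to $\lambda(W\cap B)$. Pigeonhole two nonadjacent slabs and let $\varepsilon\to0$.

The resulting block of the Gram matrix has norm $\gtrapprox M$, entries $\lessapprox M^{-2}$, and $\lessapprox M^3$ rows and columns. So it maps some $F$ with $\|F\|_2^2=M^3$ to a function of size $\gtrapprox M$ at $\gtrapprox M^3$ points. Lemma 2 gives sets $P,Q$ of size $\approx M^3$, separated in time by $\approx M^2$, such that $P$ resonates with $Q$.

Cut $Q$ into $\lessapprox M^{3/2}$ cubes of side $MR^{-o(1)}$. Take them so small that the error in linearizing $\Phi(p-\cdot)$ on each is much less than the lower bound in (2.5). By (P), a dense subset of $P$ resonates with one piece $Q_0$, and $|Q_0|\approx M^{3/2}$.

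Fix $q_0=(y_0,s_0)\in Q_0$. Then $\nabla\Phi(p-q_0)=\tilde\xi_p$, where $\xi_p=-J(x-y_0)/(t-s_0)$. By (T), a disc of radius $1/M$ contains $\xi_p$ for $\lessapprox M^2$ points $p$. So there is a $1/M$-separated set $S\subset\{|\xi|\lessapprox1\}$ with
$$|S|\approx M,\qquad|\hat b(\xi)|\gtrapprox M^{3/2}\quad(\xi\in S),\qquad\text{where }\hat b(\xi)=\sum_{q\in Q_0}b(q)e(-q\cdot\tilde\xi).$$
For $S'\subset S$ put $u_{S'}(q)=\sum_{\xi\in S'}c_\xi e(-q\cdot\tilde\xi)$, where $c_\xi\hat b(\xi)=|\hat b(\xi)|$. Summing against $b$ shows that $|u_{S'}|\gtrapprox|S'|$ on a dense subset of $Q_0$. We need two consequences of (T).

**Strips.** *A strip of width $\sigma\in[1/M,1]$ contains $\lessapprox\sigma^{1/2}M$ points of $S$.*

If $g$ is supported in such a strip, then $|Eg|^2\lesssim|Eg|^2*\psi$. Here $\psi$ is the measure $\sigma(1+\sigma|v|)^{-10}dv$ on the horizontal line normal to the strip. By (T), the measure $\psi*\sum_{q\in Q_0}\delta_q$ gives mass $\lessapprox\sigma$ to unit cubes and $\lessapprox1$ to unit tubes.

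Applying (2.1) on few unit squares, we find that the integral of $|\hat b|^2$ over the part of the strip with $|\xi|\lessapprox 1$ is $\lessapprox(\sigma M)^{1/2}|Q_0|$. On the other hand, $|\hat b|^2\gtrapprox M^3$ on a disc of radius $\gtrapprox1/M$ about each point of $S$. The claim follows.

**Planes.** *Suppose the points $\tilde\xi$, $\xi\in S'$, lie within $\lessapprox1/M$ of a plane. Then $|S'|\lessapprox M^{1/2}$. Moreover, $S'$ contains $\gtrapprox M^{-1/2}|S'|^4$ solutions of*
$$\tilde\xi_1+\tilde\xi_2=\tilde\xi_3+\tilde\xi_4+O(1/M).\tag{4.1}$$

The bound $|u_{S'}(q)|\gtrapprox|S'|$ persists on a tube about $q$, normal to the plane, of length $\gtrapprox M$ and radius $\gtrapprox1$. By (T), these tubes cover volume $\gtrapprox M^{5/2}$ inside a ball of radius $O(M)$. On that ball, $\int|u_{S'}|^2\lesssim M^3|S'|$, and $\int|u_{S'}|^4$ is $O(M^3)$ times the number of solutions of (4.1). Both assertions follow.

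**The contradiction.** Partition $S$ using a grid of squares of side $\sigma=R^{-o(1)}$. By the strip bound, we can choose $\sigma$ so that any three rows and three columns contribute much less than the lower bound for $|u_S|$.

At each point where $|u_S|\gtrapprox M$, there are then two squares, separated by $\sigma$ in both coordinates, that each contribute $\gtrapprox M$. Pigeonholing gives two such pieces $S_1,S_2$ with $|u_{S_1}u_{S_2}|\gtrapprox M^2$ on a set of volume $\gtrapprox M^{3/2}$ near $Q_0$.

For $v=(v',v_3)\in M^{-1}\mathbb Z^3$, let $S_v$ be the set of $\xi\in S_1$ that have a partner $\xi'\in S_2$ with $|\tilde\xi-\tilde\xi'-v|\le1/M$. Then $\sum_v|S_v|\lessapprox M^2$. Integrating $|u_{S_1}\overline{u_{S_2}}|^2$ over a ball of radius $O(M)$ gives $\sum_v|S_v|^2\gtrapprox M^{5/2}$. By Cauchy–Schwarz,
$$\sum_v|S_v|^3\gtrapprox M^3 .$$

The set $S_v$ lies within $\lessapprox1/M$ of the line $\xi\cdot Jv'=v_3+\phi(v')$. Both coordinates of $v'$ have size $\approx1$, so $|\phi|\approx1$ on the unit direction of this line. Equation (4.1) implies $|(\xi_1-\xi_3)\cdot J(\xi_1-\xi_4)|\lessapprox1/M$. Hence, for a solution in $S_v$, one of $\xi_3,\xi_4$ is within $\lessapprox M^{-1/2}$ of $\xi_1$.

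Let $C_v$ count the pairs $(\xi,\zeta)\in S_v^2$ that are this close. The number of solutions in $S_v$ is $\lesssim C_v|S_v|$. The plane bound now gives
$$\sum_vC_v\gtrapprox M^{-1/2}\sum_v|S_v|^3\gtrapprox M^{5/2}.$$

For an upper bound, count the triples $(\xi,\zeta,v)$ with $1+M|\xi-\zeta|\sim d\lessapprox M^{1/2}$.

- There are $\lessapprox M$ choices of $\xi$.
- There are $\lessapprox\min(d^2,M^{1/2})$ choices of $\zeta$, by separation and the plane bound for the tangent plane.
- Since $|(\xi-\zeta)\cdot Jv'|\lessapprox1/M$, the partner $\xi'$ lies in a strip of width $\lessapprox1/d$. So there are $\lessapprox Md^{-1/2}$ choices of $v$.

Thus $\sum_vC_v\lessapprox M^2\max_d d^{-1/2}\min(d^2,M^{1/2})=M^{19/8}$. Since $19/8<5/2$, this is a contradiction.

## 5. Case (B): critical pairs

Replace $W$ by $W_I$. By (2.4), some unit square $\tau$ with integer centre of size $O(\log R)$ has $\lambda(W,\tau)\gtrapprox\rho$. Passing to its coordinates is an integer shear, which preserves our hypotheses. So we may assume that $\lambda(W,\tau_0)\gtrapprox\rho$ for $\tau_0=[-\frac12,\frac12]^2$.

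Define
$$\Theta(p,\xi)=\sum_{q\in W,\ |p-q|\le100\rho}\big(1+|x-y+(t-s)J\xi|^2/\rho\big)^{-1}.$$
The integral of each summand over $\tau_0$ is $\lessapprox(1+|p-q|^2/\rho)^{-1}$. So (B) gives $\int_{\tau_0}\Theta(p,\xi)\,d\xi\lessapprox1$.

Let $V\subset W$, and let $\tau\subset\tau_0$ be a dyadic square of side $\eta$ such that $n:=\eta^2\rho$ is a positive power of $R$. Call $(V,\tau)$ *critical* if
$$\lambda(V,\tau)\gtrapprox|\tau|\rho\qquad\text{and}\qquad\mathbb E_{\xi\in\tau}\Theta(p,\xi)\lessapprox1\quad(p\in V).$$
Thus $(W,\tau_0)$ is critical. If a critical set is split into few parts, one part is critical.

In $\tau$-coordinates, a critical set has $\lambda(V)\gtrapprox\rho$, and its times lie in an interval of length $n\rho$. It also satisfies
$$|W\cap B(p,r)|\lessapprox1+r^2/n\qquad(p\in V,\ 1\le r\le20n),\tag{5.1}$$
because each point counted contributes $\gtrsim(1+r^2/n)^{-1}$ to $\Theta(p,\xi)$ for every $\xi\in\tau$. A *cell* is a dyadic cube of side $n$ in $\tau$-coordinates. Each cell contains $\lessapprox n$ points of $V$.

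**Lemma 5 (smaller squares).** *Let $(V,\tau)$ be critical. Partition $\tau$ into equal dyadic squares $\tau'$, with $|\tau'|\rho$ a positive power of $R$. Then $(V',\tau')$ is critical for some $\tau'$ and some $V'\subset V$.*

*Proof.* Let $\theta$ be a square of side $\rho^{-1/2}$. On $\theta$, the function $\Theta(p,\cdot)$ is constant up to a bounded factor. The points with $\Theta(p,\xi_\theta)\sim a$ number $O(a)$ in each unit cube of $\theta$-coordinates. Summing (2.1) over dyadic $a$ and using (T), we get
$$\int_\theta\Big|\sum_pF(p)e(p\cdot\tilde\xi)\Big|^2\lessapprox\rho\sum_p|F(p)|^2\int_\theta\Theta(p,\cdot)^{1/2}.$$
Let $\Omega_p$ be the union of the squares $\tau'$ on which $\Theta(p,\cdot)$ has average greater than $R^\varepsilon$. Then $|\Omega_p|\lessapprox R^{-\varepsilon}|\tau|$. Summing over $\theta$ and applying Cauchy–Schwarz gives
$$\int_\tau\Big|\sum_{p\in V}F(p)1_{\Omega_p}(\xi)e(p\cdot\tilde\xi)\Big|^2\lessapprox R^{-\varepsilon/2}|\tau|\rho\,\|F\|_2^2 .$$
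Hence $\sum_{\tau'}\lambda(\{p\in V:\tau'\not\subset\Omega_p\},\tau')\gtrapprox|\tau|\rho$. Choose the largest term and let $\varepsilon\to0$. ∎

**Lemma 6 (stars).** *Let $(V,\tau)$ be critical and fix $L$. There are $P,Q_1,\dots,Q_L\subset V$, each of size $\approx n$ and each within one cell, such that $P$ resonates with every $Q_l$. In $\tau$-coordinates, these sets lie in a ball of radius $\lessapprox n$ and are pairwise separated in time by at least $n$.*

We call such a configuration a *star* with centre $P$.

*Proof.* Work in $\tau$-coordinates, and split time into dyadic intervals $I$ of length $n$. By (5.1) and Schur's test, $\lambda(V_I)\lessapprox1$.

Let $K=R^\varepsilon$. By subadditivity, we can restrict $V$ to a cube of side $Kn$ so that $\lambda:=\lambda(V)\gtrapprox K$. Then $|V|\lessapprox K^3n$. Take a top eigenvector $F$ with $\|F\|_2^2=n$, and put $u_I(p)=\sum_{q\in V_I}\mathcal K(p-q)F(q)$. On $V$,
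$$\sum_Iu_I=\lambda F,\qquad\sum_I\|u_I\|_2^2\le\lambda\sum_I\lambda(V_I)\|F1_{V_I}\|_2^2\lessapprox\lambda n .$$

For each $p$, delete the $3L+3$ largest terms $u_I(p)$. The deleted sum has squared norm $\lessapprox\lambda n$, which is much less than $\lambda^2n$. There are $O(K)$ intervals, so the largest remaining modulus $m(p)$ satisfies $\sum_pm(p)^2\gtrapprox n$.

Among the deleted intervals we can find $L$ that are pairwise nonadjacent, and neither equal nor adjacent to the interval of $p$. For these,
$$m(p)\le|u_I(p)|\lesssim\|F\|_1/n\lessapprox K^{3/2}.$$
So $m(p)\ge K^{-2}$ for $\gtrapprox K^{-3}n$ points $p$. Pigeonhole the $L$ intervals and the cell of $p$, and let $\varepsilon\to0$. Then apply Lemma 2 and (P) to each interval in turn. ∎

**Exhaustion.** Let "good" be a property, defined with $R^{o(1)}$ losses, of sets of $\gtrapprox n$ points in one cell. Suppose that, along every subsequence, every critical subset of a critical set $V$ contains a good set. *Then $V$ has a critical subset whose intersection with each cell is empty or good.*

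To see this, greedily remove from each cell sets that are good with losses $R^\varepsilon$. At most $R^{2\varepsilon}$ sets are removed per cell. The remainder is not critical along any subsequence. Sort the removed sets into $R^{2\varepsilon}$ classes, with at most one set per cell in each class. Choose the class of largest norm and let $\varepsilon\to0$.

## 6. Case (B): the points lie in horizontal planes

Call a critical pair *homogeneous with profile $f$* if, in $\tau$-coordinates,
$$\#\{q\in W:|x-y|\le2n,\ |t-s|\le n^\gamma\}=n^{f(\gamma)+o(1)}$$
for all $p\in V$ and each rational $\gamma\in[0,1]$. By pigeonholing and a diagonal argument, every critical set has a homogeneous critical subset. The profile is nondecreasing and at most $1$. The definition and (5.1) give, in every cell:

- **(H1)** a time interval of length $n^\gamma$ contains $\lessapprox n^{f(\gamma)}$ points of $V$;
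- **(H2)** the times of $V$ are covered by $\lessapprox n^{1-f(\gamma)}$ such intervals.

**Proposition 7.** *If $f(0)\ge0.98$, then $f(0)=1$.*

*Proof.* **Step 1: $f(1/4)=1$.** Suppose that $f(1/4)=1-2\kappa<1$. Take a star with $L\ge1+3/(2\kappa)$.

Cut time into layers of thickness $n^{-0.01}$. By (H2), each cell has $\lessapprox N:=n^{0.03}$ occupied layers. Within a layer we may freeze the time, since this changes $\Phi$ by $\lessapprox n^{-0.01}$. By (P), we may assume that each $Q_l$ lies in one layer and has $\gtrapprox n/N$ points. By (H1), $P$ has at least $n^\kappa$ layers, separated by $n^{1/4}$, each with $\gtrapprox n/N$ points.

Dilate by $1/n$, so that the phase becomes $n\Phi$. Let $n^{\nu(\beta)+o(1)}$ be the largest number of these layers in an interval of length $n^{-\beta}$. Then $\nu(\kappa/2)>0$ and $\nu(3/4)=0$. So $\nu(\beta)>\nu(1.1\beta)$ for some $\beta\in[\kappa/2,3/4)$. This gives a family of layers $P_i$, whose number is a positive power of $n$, with mutual time distances in $[n^{-1.1\beta},n^{-\beta}]$.

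Put $k=1+\lfloor3/(4\beta)\rfloor\le L$, and let $\mathbf q$ be uniform in $Q_1\times\dots\times Q_k$. Multiply the resonance inequalities. For suitable unimodular $a(p)$, the functions
$$Z_i(\mathbf q)=\mathbb E_{p\in P_i}\,a(p)\,e\Big(n\sum_{l\le k}\Phi(p-q_l)\Big)$$
then satisfy $\mathbb E|Z_i|\gtrapprox1$. By Hölder's inequality, $\mathbb E_{\mathbf q}(\mathbb E_i|Z_i|)^k\gtrapprox1$. Repeated indices contribute a negative power of $n$. So $\mathbb E|Z_1\cdots Z_k|\gtrapprox1$ for $k$ distinct layers, after relabelling. Absorbing the terms that depend on one side only, we obtain
$$\Big|\mathbb E\,a(\mathbf p)b(\mathbf q)\,e\Big(n\sum_{i,l\le k}\frac{x_i\cdot Jy_l}{t_i-s_l}\Big)\Big|\gtrapprox1,\qquad|a|,|b|\le1 .$$

Let $\Lambda_0\ge\dots\ge\Lambda_{k-1}$ be the singular values of the Cauchy matrix $(n/(t_i-s_l))$. Then
$$n^{1-1.1\beta i}\lessapprox\Lambda_i\lessapprox n^{1-\beta i}.$$
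The upper bound follows from Taylor expansion in $t$. The lower bound follows by inverting an $(i+1)\times(i+1)$ submatrix with Cauchy's determinant formula.

By (5.1), each $x_i$ and each $y_l$ lies in a given disc of radius $n^{-1/2}$ with probability $\lessapprox N/n$. Consider a box in $\mathbb R^{2k}$, in any orientation, with sides $\Lambda_i^{-1}$ each taken twice. It has probability $\lessapprox N^k\prod_i\max(\Lambda_i^{-1},n^{-1/2})^2$. So (2.2) gives
$$1\lessapprox N^{2k}\prod_{i=0}^{k-1}\max(\Lambda_i^{-1},\Lambda_i/n)^2 .$$
Every maximum is $\lessapprox1$. There are at least $k/2$ indices $i\ge(k-1)/2$. For these, $3/16\le\beta i\le3/4$, and the maximum is $\lessapprox n^{-1/6}$. Thus $1\lessapprox n^{0.06k-k/6}$, which is false.

**Step 2.** Let $\gamma_*=\inf\{\gamma:f(\gamma)=1\}\le1/4$. If $\gamma_*=0$, then (H2) shows that each cell has few occupied unit time intervals. Lemma 6 and (H1) then give $f(0)=1$. So suppose that $\gamma_*>0$, and put $M=n^{\gamma_*}$.

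Take a star with $L=2$. By (H2) and (P), we may assume that each of $P,Q_1,Q_2$ lies in a time interval of length $M$. After a translation, write their points as $p=(nx,t_0+Mt)$ and $q=(ny,s_l+Ms)$, with $|x|,|y|\lessapprox1$ and $t,s\in[0,1]$.

Put $\Delta_l=(t_0-s_l)/n$. Then $|\Delta_1|,|\Delta_2|,|\Delta_1-\Delta_2|\approx1$. By (5.1), each of $x,y$ lies in a given disc of radius $n^{-1/2}$ with probability $\lessapprox1/n$.

Up to terms depending on one point only, and an error $\lessapprox M^2/n$,
$$\Phi(p-q)=nX_1\cdot Y_1+M(X_2\cdot Y_2+X_3Y_3+X_4Y_4)=:\langle X(p),Y(q)\rangle,$$
where
$$X=(x,\ tx,\ t,\ \phi(x)),\qquad Y=\Big(\Big(1+\frac{Ms}{n\Delta_l}\Big)\frac{Jy}{\Delta_l},\ -\frac{Jy}{\Delta_l^2},\ \frac{\phi(y)}{\Delta_l^2},\ -\frac s{\Delta_l^2}\Big).$$
Choose independent random points $p,p'\in P$, $q_1\in Q_1$ and $q_2,q_3\in Q_2$. Multiply three resonance inequalities, one of them conjugated, and apply Cauchy–Schwarz. This gives
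$$\big|\mathbb E\,a(p)\overline{a(p')}\,e\big(\langle X(p)-X(p'),\,Y(q_1)+Y(q_2)-Y(q_3)\rangle\big)\big|\gtrapprox1 .$$
We may restrict to $|t-t'|,\ |\phi(x-x')|,\ |y_2-y_3|\ge n^{-\varepsilon}$, since the excluded events have polynomially small probability. For $|t-t'|$ this uses (H1) and the definition of $\gamma_*$. We now estimate the box probabilities in (2.2).

Fix a box for $X(p)-X(p')$, and put $v=x-x'$. The quantities
$$v,\qquad t-t',\qquad(t-t')x+t'v,\qquad x\cdot Jv$$
are known to within $\lessapprox1/M$. Pairing the third with $Jv$ determines $t'$ to within $\lessapprox n^\varepsilon/M$, and hence $x$ to within $\lessapprox n^{2\varepsilon}/M$. Given $p$, the point $x'$ is known to within $O(1/n)$. So $\omega_X\lessapprox n^{4\varepsilon-1}M^{-2}$.

Fix a box for $Y(q_1)+Y(q_2)-Y(q_3)$. Its first two components determine $y_1$ and $y_2-y_3$ to within $\lessapprox1/M$. The third then confines $y_2$ to a strip of width $\lessapprox n^\varepsilon/M$. Given $q_2$ and $q_3$, the first component determines $y_1$ to within $\lessapprox M/n\le n^{-1/2}$. So $\omega_Y\lessapprox n^{\varepsilon-1}M^{-3}$.

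Now (2.2) gives $1\lessapprox n^2M^4\omega_X\omega_Y\lessapprox n^{5\varepsilon}/M$. This is false for small $\varepsilon$. ∎

We next verify the hypothesis of Proposition 7 for a very small square, and then work back to $\tau_0$.

**Proposition 8.** *There is a critical pair $(V_0,\tau_0)$ such that, in every cell, the points of $V_0$ have few distinct times.*

*Proof.* Set $k=10^5$, $u=1/(4k)$, $L=400/u$ and $\epsilon=u/L$. Let $m$ be a large fixed integer. Define $M$ by $M^{2m}\sim\rho^{1-u}$, and put $\eta_j=M^{-j}$ and $n_j=\eta_j^2\rho$. Thus $n_m\sim\rho^u$.

**Step 1: a chain of critical pairs.** We construct homogeneous critical pairs $(V_j,\tau_j)$, $0\le j\le m$, with profiles $f_j$. Both $V_j$ and $\tau_j$ decrease with $j$, and $\tau_j$ has side $\eta_j$.

Let $N_i(p)$ count the points $q\in W$ with
$$|t-s|\le\rho M^{-4},\qquad|x-y+(t-s)J\xi|\le\rho\eta_i,$$
where $\xi$ is the centre of $\tau_{\max(i-4,0)}$.

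Stage $0$ starts from $(W,\tau_0)$. Stage $j>0$ starts from the pair that Lemma 5 produces from $(V_{j-1},\tau_{j-1})$. Pass to a homogeneous critical subset on which $N_0,\dots,N_{j+4}$ are constant up to a factor $2$.

By (5.1), in each cell this subset meets $\lessapprox n_j/N_j$ time slabs of thickness $\rho M^{-4}$, measured in the original coordinates. So by Lemma 6 and (P), each of its critical subsets contains a star, modified so that each $Q_l$ lies in one slab and has $\gtrapprox N_j$ points. By exhaustion, we choose $V_j$ so that its intersection with each cell is empty or the centre of such a modified star.

A box of width $\rho\eta_{j+4}$ in the slab of $Q_l$, parallel to $(-J\xi_{\tau_j},1)$, contains $O(N_{j+4})$ points of $Q_l$. This is a proportion $\lessapprox D_jM^{-8}$ of $Q_l$, where
$$D_j=M^8N_{j+4}/N_j .$$
Since $O(M^8)$ such boxes cover $Q_l$, we have $D_j\gtrapprox1$.

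Some cell contains $\gtrapprox\rho$ points of $V_0$, so $N_0,\dots,N_3\gtrapprox\rho M^{-10}$. By (5.1), $N_m,\dots,N_{m+3}\lessapprox n_m$. The product therefore telescopes to $\prod_{j<m}D_j\lessapprox M^{40}$. Call $j<m$ *bad* if $D_j>M^\epsilon$. There are at most $40/\epsilon$ bad indices.

**Step 2: $f_m(0)\ge0.99$.** Suppose not. By (H1), some cell contains at least $n_m^{1/100}$ points of $V_m$ whose original times are $\rho/n_m$-separated. A $\tau_m$-cell meets $O(1)$ cells at each earlier stage. Put $\sigma=n_m^{-1/200}$. We can therefore choose a set $P$ of $\gtrsim n_m^{1/200}$ of these points that lies in one cell at every stage, and in a time interval of length $\sigma\rho$. It resonates with the sets $Q_{j,l}$ from Step 1, for all $j<m$ and $l\le L$.

Shear so that $\tau_m$ is centred at $0$, translate so that $0\in P$, and dilate by $1/\rho$. The phase becomes $\rho\Phi$, and the following hold.

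- On $P$ we have $|x|\lesssim\eta_m$ and $|t|\le\sigma$. The times are $1/n_m$-separated.
- On $Q_{j,l}$ we have $|y|\lessapprox\eta_j$ and $|s-s_{j,l}|\le M^{-4}$. For fixed $j$, the $s_{j,l}$ are 1-separated and satisfy $1\le|s_{j,l}|\lessapprox1$.
- On $Q_{j,l}$, the point $y/\eta_j$ lies in a given disc of radius $M^{-4}$ with probability $\lessapprox D_jM^{-8}$.

For $\mathbf p\in P^k$ write
$$\Psi_{\mathbf p}(y,s)=\rho\sum_{i\le k}\Phi(p_i-q)=a(s)\phi(y)+b(s)\cdot y+c(s),$$
$$(a,b,c)(s)=\rho\sum_{d\ge0}s^{-d-1}\sum_{i\le k}t_i^d\,\big(1,-Jx_i,\phi(x_i)\big).$$
Since $\sigma^L\sim\rho^{-2}$, we may truncate to $d<L$. We identify $a,b,c$ with their coefficient vectors.

Let $\mathbf q$ be uniform in $\prod_{j,l}Q_{j,l}$. Multiply the resonance inequalities, average over $p\in P$, and apply Hölder's inequality with exponent $k$. This gives a unimodular function $\beta$ and a dense set $\mathcal G\subset P^k$ such that
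$$\Big|\mathbb E_{\mathbf q}\,\beta(\mathbf q)\,e\Big(\sum_{j,l}\Psi_{\mathbf p}(q_{j,l})\Big)\Big|\gtrapprox1\qquad(\mathbf p\in\mathcal G).\tag{6.1}$$
Keep only tuples with distinct entries, and only one ordering of each. We still have $|\mathcal G|\gtrapprox n_m^{500}$.

The $d$-th coefficients of $(\eta_m^2a,\eta_mb,c)$ are $O(n_m\sigma^d)$. So these vectors are covered by $\lesssim\prod_{d<L}(1+n_m\sigma^d)^4\lesssim n_m^{402}$ balls of diameter $1$. Restricting to one ball, we may assume that they vary by at most $1$ on $\mathcal G$, and that $|\mathcal G|\ge n_m$.

Define
$$d_j(\mathbf p,\mathbf p')=\eta_j^2|a-a'|+\eta_j|b-b'|.$$
Let $G_j$ be the largest size of a subset of $\mathcal G$ of $d_j$-diameter at most $M$. Then $G_m\ge n_m$.

On the other hand, $G_0=1$. Indeed, let $\mathbf p\ne\mathbf p'$. Before truncation, $(a-a')/\rho$ is a nonempty sum $\sum\pm(s-t_i)^{-1}$ with at most $2k$ poles, which are $1/n_m$-separated. Its numerator has modulus at least $n_m^{-2k}$ at a pole. By equivalence of norms on polynomials of bounded degree, its supremum on $[1,2]$ is $\gtrsim n_m^{-2k}$. So $d_0(\mathbf p,\mathbf p')\gtrsim\rho^{1/2}$, which is much larger than $M$.

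We now compare $G_{j+1}$ with $G_j$. A set of $d_{j+1}$-diameter at most $M$ has $d_j$-diameter at most $M^3$. Take such a set of size $G_{j+1}$, and let $\mathcal F$ be a maximal subset that is $M/2$-separated for $d_j$. Then
$$G_{j+1}\le|\mathcal F|\,G_j,\qquad|\mathcal F|\lesssim M^{6L}.$$

Suppose that $j$ is not bad. Average (6.1) over $\mathcal F$ and freeze the variables of the other stages. We obtain unimodular numbers $\alpha_{\mathbf p}$ such that, for a fixed $\mathbf p_0\in\mathcal F$,
$$\mathbb E_{q_{j,1},\dots,q_{j,L}}\Big|\mathbb E_{\mathbf p\in\mathcal F}\,\alpha_{\mathbf p}\,e\Big(\sum_l(\Psi_{\mathbf p}-\Psi_{\mathbf p_0})(q_{j,l})\Big)\Big|^2\gtrapprox1 .$$
In the variables $v=y/\eta_j$ and $s$, these phases have gradient $\lessapprox M^3$. So we may set $s=s_{j,l}$ and spread each $v$ over a disc of radius $M^{-4}$. The density of each $v$ is then $\lessapprox M^\epsilon\chi(v/A)^2$ for some $A\approx1$. Use this majorant and expand the square.

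For $\mathbf p\ne\mathbf p'$, the phase in the $l$-th variable is $a_l\phi(v)+b_l\cdot v$ plus a constant. By Lagrange interpolation at the $L$ points $1/s_{j,l}$, we have $|a_l|+|b_l|\gtrapprox M$ for some $l$. The corresponding Gaussian integral has modulus $A^2|\mathcal K(Ab_l,A^2a_l)|\lessapprox1/M$. Hence
$$1\lessapprox M^{L\epsilon}\big(|\mathcal F|^{-1}+M^{-1}\big).$$
Since $L\epsilon=u<1$, we conclude that $|\mathcal F|\lessapprox M^u$.

Multiplying over $j$ gives $\rho^u\lessapprox G_m\lessapprox M^{um+240L/\epsilon}$. Since $M\lesssim\rho^{1/(2m)}$, this implies $u\le u/2+120L/(\epsilon m)$. That is false for large $m$, so $f_m(0)\ge0.99$.

**Step 3: back to $\tau_0$.** Suppose that $f_{j+1}(0)\ge0.99$. By (H2), some $\tau_{j+1}$-cell has $\gtrapprox n_{j+1}^{0.99}$ points of $V_{j+1}$ in one unit time interval. In $\tau_j$-coordinates this interval has length $M^2$. So (H1) gives
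$$n_j^{f_j(0)}\gtrapprox n_{j+1}^{0.99}M^{-2}\ge n_j^{0.98}$$
if $m$ is large. By Proposition 7, $f_j(0)=1$. By induction, $f_0(0)=1$. The original times are integers, so (H2) finishes the proof. ∎

## 7. Case (B): a rich line

Put $N=\rho^{1/2}$. By Proposition 8 and (B), we can split $V_0$ into few parts such that, in each cell, each part has a single time and is $N$-separated. Keep a critical part $V$. Call its nonempty intersections with cells *slices*. We regard a slice $P$ as a subset of $\mathbb Z^2$ together with a time $t_P$.

Take a star $(P,Q)$ with $L=1$ in any critical subset of $V$. By resonance, a trigonometric polynomial $\sum_{y\in Q}b(y)e(y\cdot\xi)$, with $|b|\le1$, has size $\gtrapprox\rho$ at the points $\xi=Jx/(t_P-t_Q)$, $x\in P$. It stays this large on disjoint discs of radius $\gtrapprox1/\rho$ about these points, and the discs lie in few unit squares. Its fourth moment on the torus is therefore $\gtrapprox\rho^3$. So $Q$ has $\gtrapprox\rho^3$ additive quadruples.

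By Balog–Szemerédi–Gowers and exhaustion, we may assume that every slice satisfies
$$|P|\approx|P-P|\approx\rho,\qquad\text{and hence}\qquad iP-jP\prec P\ \text{ for fixed }i,j.\tag{7.1}$$

Let $K=\rho^\kappa$, where $\kappa>0$ is a sufficiently small absolute constant. Some square $\tau\subset\tau_0$ of side $1/K$ has $\lambda(V,\tau)\gtrapprox\rho/K^2$. For a slice $P$, let $\mathcal H_P\subset L^2(\mathbb R^2)$ be the span of the functions
$$K\chi(K(\xi-\xi_\tau))\,e(p\cdot\tilde\xi),\qquad p\in P.$$
These functions are orthonormal up to negligible errors. Call two slices $P,Q$ *linked* if $\rho\le|t_P-t_Q|\le2K\rho$ and there are unit vectors in $\mathcal H_P$ and $\mathcal H_Q$ whose inner product has modulus $\gtrapprox1$.

**Lemma 9.** *Suppose that $P$ and $P'$ are both linked to $Q$, and that $|t_{P'}-t_Q|\lessapprox\rho$. Put $m=(t_P-t_Q)/(t_{P'}-t_Q)$. Then, for every $Y\subset P'$ of diameter at most $\rho/K$, the dilate $m\cdot Y$ satisfies*
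$$m\cdot Y\prec P+B_{K^3}.$$

We abbreviate this conclusion as $P'\xrightarrow{m}P$.

*Proof.* Use the convention $\hat F(\xi)=\int F(y)e(y\cdot\xi)\,dy$. Put $\Delta=t_P-t_Q$, $K'=K\log R$ and $U=Q+B_{K'}$. Then $|U|\approx\rho K^2$.

A vector in $\mathcal H_P$ has the form $e(t_P\phi)\hat F_P$, with $F_P$ negligible outside $P+B_{K'}$. The same holds for $Q$. The inner product of two such vectors has modulus
$$|\Delta|^{-1}\Big|\iint F_P(x)\overline{F_Q(y)}\,e(-\phi(x-y)/\Delta)\,dx\,dy\Big|.$$
By Cauchy–Schwarz, there is $F$ supported in $U$, with $\|F\|_2\le1$, such that
$$\int_\Omega|\hat F|^2\gtrapprox1,\qquad\Omega=\Delta^{-1}J(P+B_{K'}).$$

Let $\nu$ be the uniform probability measure on $U$, and let $\nu_-$ be its reflection. The function $\psi=1_{3U-2U}*\nu*\nu*\nu_-*\nu_-$ equals $1$ on $U$. By (7.1), $|\hat\psi|\lessapprox|U||\hat\nu|^4$. Also $|U|\int|\hat\nu|^2=1$. Since $F=F\psi$,
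$$|\hat F|^2\lessapprox|\hat F|^2*\big(|U||\hat\nu|^4\big).$$
So $|U||\hat\nu|^4$ has mass $\gtrapprox1$ on some translate of $\Omega$. This translate therefore contains a set $A$ of measure $\approx\alpha:=1/|U|$ on which $|\hat\nu|\gtrapprox1$. In the same way we obtain $A'$ inside a translate of the set $\Omega'$ associated with $P'$. By the decay of the Fourier transform of a disc, both $A$ and $A'$ lie in $\{|\xi|\lessapprox1/K\}$.

Let $u(y)=\int_Ac(\xi)e(y\cdot\xi)\,d\xi$, where $c\hat\nu=|\hat\nu|$. Then $|u|\lessapprox\alpha$ and $\int u\,d\nu\gtrapprox\alpha$. So $|u|\gtrapprox\alpha$ on a dense subset of $U$. The same holds for the function $u'$ defined from $A'$.

Since $|U-U|\lessapprox|U|$, some translates of these two dense subsets overlap in measure $\gtrapprox|U|$. Plancherel's theorem gives
$$\|1_A*1_{-A'}\|_2^2\gtrapprox\alpha^4|U|=\alpha^3 .$$
As $\|1_A*1_{-A'}\|_1\approx\alpha^2$, some $A''\subset A'$ of measure $\gtrapprox\alpha$ lies in a translate of $A$.

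Because $Q$ is $N$-separated, the integral of $|\hat\nu|^2$ over any disc of radius $1/N$ is $\lessapprox\rho^{-2}$. So $A''$ meets $\gtrapprox\alpha\rho^2\approx\rho/K^2$ of the discs forming the translate of $\Omega'$. Let $P''\subset P'$ be the corresponding points. Then $P''$ has diameter $\lessapprox\rho/K$, and $m\cdot P''$ lies in one translate of $P+B_{K^3}$.

Finally, $Y-P''$ is a subset of $P'-P'\prec P'$ of diameter $\lessapprox\rho/K$. By separation, it has $\lessapprox\rho/K^2\lessapprox|P''|$ points. So $Y\prec P''$, and the lemma follows. ∎

Arrows can be composed. If $P'\xrightarrow{m}P$ and $Y\prec P'+B_r$, with $\operatorname{diam}Y+2r\le\rho/K$, then
$$m\cdot Y\prec P+B_{|m|r+K^3}.\tag{7.2}$$

### Many dilations of one slice

As in the proof of Lemma 6, in $\tau$-coordinates some cube $B$ of side $K\cdot\rho/K^2$ has $\lambda(V\cap B)\gtrapprox K$. In the original coordinates, $B$ is a tube of width $\rho$ and length $K\rho$, so it meets $O(K)$ slices. The sum of the projections onto their spaces $\mathcal H_P$ has norm $\gtrapprox K$.

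Hence there are a unit vector $g$, a number $\delta\gtrapprox1$, and $\gtrapprox K$ slices with unit vectors $g_P\in\mathcal H_P$ such that $\langle g_P,g\rangle\ge\delta$. We may assume that their times are $\rho$-separated.

Order these slices by time, and group them into consecutive blocks of $\lceil2\delta^{-2}\rceil$. Expanding $\|\sum g_P\|^2$ shows that each block contains a linked pair. At least half of the blocks span time $\lessapprox\rho$. This gives $\gtrapprox K$ disjoint linked pairs $(P_i,P_i')$, with times satisfying $|t_i-t_i'|\lessapprox\rho$.

Join $i$ and $j$ if $P_i,P_j$ are linked and $P_i',P_j'$ are linked. Each vector $g_{P_i}\otimes g_{P_i'}$ has inner product at least $\delta^2$ with $g\otimes g$. Expanding the squared norm of their sum shows that this graph has edge density $\gtrapprox1$. For an edge $ij$, Lemma 9 gives
$$P_i\xrightarrow{\alpha_{ij}}P_j'\xrightarrow{\beta_{ji}}P_i,\qquad\alpha_{ij}=\frac{t_j'-t_i'}{t_i-t_i'},\qquad\beta_{ji}=\frac{t_i-t_j}{t_j'-t_j}.$$
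These multipliers have modulus between $R^{-o(1)}$ and $2K$.

Choose two vertices, labelled $1$ and $2$, with $\gtrapprox K$ common neighbours. Fix one common neighbour $j_0$, and put $\omega=\alpha_{2j_0}\beta_{j_01}$. For each common neighbour $j$, both
$$m_j=\alpha_{1j}\beta_{j1}\qquad\text{and}\qquad m_j'=\alpha_{1j}\beta_{j2}\,\omega$$
are products along chains of arrows from $P:=P_1$ to itself.

The ratios $m_j'/m_j=\omega(t_2-t_j)/(t_1-t_j)$ are $O(K^3)$ and are separated by $\gtrapprox K^{-2}$. Since $|m_j|\gtrapprox1$, the pairs $(m_j,m_j')$ are $K^{-6}$-separated. So among the numbers $m_j,m_j'$ there is a $K^{-6}$-separated set $\mathcal M_0\subset[-K^5,K^5]$ with $|\mathcal M_0|\ge K^{1/3}$. Taking $j$ with $|t_j-t_1|\gtrapprox K\rho$, we also find $m_*=m_j$ with $|m_*|\ge K$.

Define
$$\mathcal M=\Big\{\sum_{i=0}^{17}a_im_*^{12i}:\ a_i\in\mathcal M_0\Big\}.$$
By looking at the highest differing digit, we see that $\mathcal M$ is $K^{-7}$-separated and $|\mathcal M|\ge K^6$.

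Apply (7.2) and (7.1) a bounded number of times. There is an absolute integer $C$ such that, if $\kappa$ is small enough, every $Y\subset P$ of diameter at most $\rho^{3/4}$ satisfies
$$m\cdot Y\prec P+B_{K^C}\quad\text{and}\quad|m|\le K^C\qquad(m\in\mathcal M).\tag{7.3}$$
Put $\mu=m_*^C$. When (7.2) is iterated for powers of $m_*$, the errors form a geometric series. So the same sets $Y$ satisfy $\mu\cdot Y\prec P+B_{|\mu|K^5}$, that is,
$$Y\prec\mu^{-1}\cdot P+B_{K^5}.\tag{7.4}$$

### Reducing the error from $K^C$ to $K^5$

Choose $Y_0\subset P$ of diameter at most $\rho^{2/3}$ with $\gtrapprox\rho^{1/3}$ points. By (7.4), there is an $N/2$-separated set $Z\subset\mu^{-1}\cdot P$, with $|Z|\gtrapprox\rho^{1/3}$, lying within $K^5$ of a translate of $Y_0$.

Fix $m\in\mathcal M$. We can split $Z$ into few pieces so that, on each piece, there are maps $\pi_0,\pi_1,\pi_2$ into $P$ and constants $c_0,c_1,c_2$ with
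$$\begin{aligned}mx&=c_0+\pi_0(x)+O(K^{C+5}),\\ \pi_0(x)&=c_1+\mu^{-1}\pi_1(x)+O(K^5),\\ mx&=c_2+\mu^{-1}\pi_2(x)+O(1).\end{aligned}$$
The first line comes from (7.3) for $Y_0$. The second comes from (7.4) for the image of $\pi_0$. The third comes from (7.3) for $\mu\cdot Z$, since $|\mu|\ge K^C$. All these sets have diameter at most $\rho^{3/4}$ when $\kappa$ is small.

The three relations confine $\pi_2(x)-\pi_1(x)$ to a disc of radius $O(|\mu|K^{C+5})\le N$. This vector belongs to $P-P\prec P$, and $P$ is $N$-separated, so it takes few values. Split further to make it constant. The last two relations then give
$$mx=c_3+\pi_0(x)+O(K^5)$$
on each of few pieces of $Z$.

Consequently, for every $m\in\mathcal M$, a dense set of pairs $x\ne x'$ in $Z$ satisfies
$$m(x-x')\in P-P+B_{O(K^5)}.$$
By averaging, a single vector $v=x-x'$, with $|v|\ge N/2$, satisfies this for $\gtrapprox K^6$ values of $m$. The points $mv$ are separated by $NK^{-7}/2$, which is much larger than $K^5$. So $P-P$ has $\gtrapprox K^6$ points within $O(K^5)$ of the line $\mathbb Rv$.

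Since $P-P\prec P$, the slice $P$ has $\gtrapprox K^6$ points in a strip of width $O(K^5)$. Some horizontal unit tube therefore contains $\gtrapprox K$ points of $W$. This contradicts (T).

Both cases of Proposition 4 are impossible, and Theorem 1 follows. ∎
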